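\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{propos}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corol}[lemma]{Corollary}
\newtheorem{defin}[lemma]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\extd}{\mathrm{d}}
\newcommand{\db}{\bar\partial}
\newcommand{\nb}{\bar\nabla}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\proof}{{\noindent {\bfseries Proof:}\quad }}

\title{Nekrasov's Equation for Coherent Sheaves and its Classical Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
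We solve the equation $\sum_i[Z_i^\dagger,Z_i]=m\hbar$ for an inner product on the sections of a coherent sheaf on $\C^n$ of any pure dimension $m\ge 2$, as proposed by Bhattacharya and Kontsevich. The support may be curved, and both it and the sheaf may have arbitrary isolated singularities. At infinity we require a polystable bundle on a smooth transversal hyperplane section. We show that each Hermitian Yang--Mills metric on this bundle is the boundary value of exactly one solution, for every $\hbar>0$. We then prove Nekrasov's conjecture on the limit $\hbar\to0$ in the same generality: the solutions converge to a Hermitian Yang--Mills metric on the sheaf twisted by $K_X^{-1/2}$, where $X$ is the support. The method is to regard the inner product as a Hermitian structure on the dual module, where the equation becomes a fixed point problem for an order preserving map. Cones over projective manifolds are treated as an example.
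\end{abstract}

\maketitle

\section{Introduction}

A coherent sheaf on $\C^n$ is a finitely generated module $M$ over $\C[z_1,\dots,z_n]$, and an inner product on $M$ turns the coordinates into commuting unbounded operators $Z_i$. In this paper we look for inner products satisfying Nekrasov's equation
\begin{equation}\label{nek}
\sum_{i=1}^n[Z_i^\dagger,Z_i]\,=\,m\hbar\ ,
\end{equation}
where $m$ is the dimension of the support $X$. For $X=\C^n$ this is the Hermitian Yang--Mills equation on noncommutative $\C^n$. For smaller $X$ it quantises $X$ as a minimal submanifold, and Arnlind, Hoppe and Kontsevich \cite[\S6.4]{AHK} ask which modules carry a solution. Bhattacharya and Kontsevich \cite[\S2.3.3]{BK} record two conjectures of Nekrasov for torsion free sheaves framed at infinity: that there is a unique solution with a suitable boundary condition, and that it tends to a classical Hermitian Yang--Mills metric as $\hbar\to0$. They propose that all this extends to pure sheaves of any dimension, with the framing replaced by a Hermitian Yang--Mills metric at infinity. We prove both parts of this extension for $m\ge2$, for sheaves which near infinity are vector bundles on a smooth variety transversal to the hyperplane there.

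For $X=\C^2$, solutions come from the ADHM construction of Nekrasov and Schwarz \cite{NS}, see also \cite{Fu,Ne}, and rotationally symmetric solutions on $\C^n$ appear in \cite{KS}. On curved supports the work we know of concerns curves. Cornalba and Taylor \cite{CT} solved the equation perturbatively using the Bergman projection, and found the metaplectic correction at first order. Exact solutions for particular curves are studied in \cite{AHK,CDHM,FH}. We know of no general existence theorem in the literature for curved supports of higher dimension, or for nontrivial bundles at infinity. The classical counterpart of our existence theorem goes back to Bando \cite{Ba}.

Our formulation resembles the treatment of metrics by Beggs and Majid \cite{BM}. They take a metric on a module $E$ to be a Hermitian structure $G:\overline E\to E^\circ$ between the conjugate and the dual. Compatibility is imposed on $G^{-1}$, viewed in $\overline E\otimes E$, with the connection acting on one factor and its conjugate on the other \cite[\S3.3]{BM}. For us the connection is $v\mapsto\sum\extd z_i\otimes z_iv$, their generalised braiding is just the flip, and $G^{-1}$ is a reproducing kernel. In our setting the inequality $\sum[Z_i^\dagger,Z_i]\le m\hbar$ becomes a \emph{linear} compatibility condition on $G^{-1}$. We obtain our solution as the largest Hermitian structure below a barrier which obeys it, as in Perron's method for harmonic functions.

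Section~2 states the results, Theorems~\ref{main} and~\ref{limit}. The conjectures in \cite{BK} are informal and leave the boundary condition open, so we also make it precise there. Section~3 studies Gaussian inner products. H\"ormander's estimate bounds their self-commutators, much as in \cite{Be}, but on a curved support it loses a term of order $|z|^{-2}$, which no decaying barrier can absorb. Proposition~\ref{second} recovers this term, and it is the source of the twist by $K_X^{-1/2}$. Section~4 proves existence, uniqueness and regularity, Section~5 takes the classical limit, and Section~6 checks the twist against an exact solution on the quadric cone. We make no claim about curves or about sheaves singular at infinity, and we do not prove that polystability at infinity is necessary for (\ref{nek}).

\section{Coherent sheaves and the boundary condition}

\subsection{Preliminary background}
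Let $\CE$ be a coherent sheaf on $\mathbb P^n$, pure of dimension $m\ge2$, with reduced support $\bar X$. We suppose throughout that along the hyperplane at infinity $\bar X$ is smooth and transversal to the hyperplane, and that $\CE$ is a vector bundle on $\bar X$ there. Put
\[
X=\bar X\cap\C^n,\qquad Y=\bar X\setminus X,\qquad M=\Gamma(\C^n,\CE),\qquad r=|z|,\qquad \rho=(1+r^2)^{1/2}.
\]
The points where $\bar X$ is singular, or $\CE$ is not a vector bundle on it, form a subvariety missing a hyperplane, hence a finite set $\Sigma$. We write $E$ for the bundle given by $\CE$ on $X^\circ=X\setminus\Sigma$.

We give $X^\circ$ the K\"ahler metric $\omega$ and the volume $\extd V$ induced from $\C^n$. Indices $a,b,c$ refer to a unitary frame and are summed when repeated, and $\Delta\psi=\psi_{a\bar a}$. The curvature $\Theta_{a\bar b}=[\nabla_a,\nabla_{\bar b}]$ of a smooth Hermitian metric $h$ on $E$ changes by $\psi_{a\bar b}$ when $h$ is replaced by $he^{-\psi}$. We regard $\Theta$ and $\CR=\Theta+\mathrm{Ric}$, the curvature of $E\otimes K_X^{-1}$, as Hermitian operators on $E$-valued $(0,1)$-forms. We write $\tr$ for the partial trace over the form index. The second fundamental form $\II=(z_{i,ab})$ obeys
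\begin{equation}\label{gauss}
\sum_iz_{i,a}\overline{z_{i,b}}=\delta_{ab}\ ,\qquad \sum_iz_{i,ab}\overline{z_{i,c}}=0\ ,\qquad \tr\mathrm{Ric}=-|\II|^2=-\sum_{i,a,b}|z_{i,ab}|^2 .
\end{equation}
Thus the Hermitian Yang--Mills equation for the locally defined bundle $E\otimes K_X^{-1/2}$ is the vanishing of
\[
K(h)\,=\,\tr\Theta(h)-\tfrac12|\II|^2\ .
\]

By purity $M$ is a torsion free $\C[X]$-module. Generators of its dual embed it in a free $\C[X]$-module, as a subbundle over $X^\circ$. The metric $h^\flat$ induced from the constant one has $\tr\Theta(h^\flat)\le0$. Let $\CO$ be the space of holomorphic sections of $\CE$ over $\C^n$, viewed by this embedding as vector valued functions on $X$. It is a Fr\'echet space under locally uniform convergence, in which the sections of any coherent subsheaf form a closed subspace \cite{GR}.

\subsection{Conical metrics}

\begin{defin}
A metric $h_0$ on $E$ is {\em conical} if near infinity $h_0=r^{2\kappa}\bar h$, where $\kappa$ is real and locally constant and $\bar h$ is a smooth metric on $\CE$ near $Y$. Its {\em boundary value} is $(\kappa,\bar h|_Y)$. It is {\em admissible} if also $K(h_0)=O(r^{-3})$.
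\end{defin}

\begin{lemma}\label{cone}
At infinity $\nabla^k\II=O(r^{-1-k})$. For conical $h_0$ we have $\Theta=O(r^{-2})$, and the curvature form $\CR$ extends smoothly over $Y$. Every Hermitian Yang--Mills metric on $\CE|_Y$ has a conformal multiple which, with a suitable $\kappa$, is the boundary value of an admissible metric. On each component of $Y$ the exponent $\kappa$ is unique, and the conformal factor is unique up to a constant.
\end{lemma}
\proof Near a point of $Y$ choose coordinates $(w_0,w')$ on $\bar X$ with $Y=\{w_0=0\}$ and $z=f(w_0,w')/w_0$, where $f$ is holomorphic and $(f,\partial f/\partial w')$ has rank $m$. Putting $w_0=\zeta/R$ shows that on annuli $R^{-1}X$ converges smoothly, at rate $R^{-1}$, to the cone over $Y$. Likewise $R^{-2\kappa}h_0$ converges to $r^{2\kappa}h_Y$, where $h_Y=\bar h|_Y$. This gives the decay estimates, and also
\[
r^2K(h_0)\,=\,\tr_Y\Theta(h_Y)-(m-1)\kappa-\tfrac12s_Y+O(r^{-1})\ .
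\]
Here $Y$ has the Fubini--Study metric and $s_Y$ is the function $r^2|\II|^2$ of the cone. If $\tr_Y\Theta(h_Y)$ is a constant $\lambda$, then $h_Ye^{-\phi}$ makes the leading term vanish exactly when $\Delta_Y\phi=(m-1)\kappa+\frac12s_Y-\lambda$. This is soluble for just one $\kappa$ on each component. Finally, $r^2|w_0|^2$ and $|w_0|^{2m+2}\extd V$ are smooth and positive across $Y$, so $\CR$ extends.\quad$\square$

\medskip
By the Donaldson--Uhlenbeck--Yau theorem \cite{UY}, admissible metrics therefore exist whenever $\CE$ is polystable on each component of $Y$. This is automatic in rank one, and so for $M=\C[X]$.

Fix a conical $h_0$, and $r_0$ with $r<r_0$ on $\Sigma$. Let $\CH$ consist of those $v\in\CO$ for which
\[
\|v\|_0^2\,=\,\int_{X\cap\{r\ge r_0\}}|v|^2_{h_0}\,e^{-r^2/\hbar}\,\extd V
\]
is finite. For real $s$, let $\CH^s$ be the same space for the conical metric $\rho^{2s}h_0$. By the mean value inequality and the maximum principle these are Hilbert spaces, continuously included in $\CO$. By Montel's theorem $\CH^s\to\CH^t$ is compact for $s>t$. For the same reason, changing $r_0$, or changing $h_0$ with its boundary value fixed, gives an equivalent norm whose square differs by a compact form. So the following notion depends only on the boundary value.

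\begin{defin}
An inner product on $M$ is {\em asymptotic to $h_0$} if it equals $\la gv,w\ra_0$ for a positive invertible operator $g$ on $\CH$ with $g-1$ compact.
\end{defin}

\subsection{The main results}
Given an inner product on $M$, let $Z_i$ be multiplication by $z_i$, with domain $M$, and $Z_i^\dagger$ its adjoint in the completion. We interpret (\ref{nek}) as an equality of self-adjoint operators.

\begin{defin}\label{soln}
The inner product is a {\em solution} if $M$ is contained in $\bigcap_i\mathrm{dom}\,Z_i^\dagger$, is a core for the closed form $\sum\|Z_i^\dagger v\|^2$ on this domain, and
\[
\sum_i\|Z_iv\|^2-\sum_i\|Z_i^\dagger v\|^2\,=\,m\hbar\,\|v\|^2\ ,\qquad\forall\,v\in M\ .
\]
\end{defin}

\begin{theorem}\label{main}
Let $h_0$ be admissible. For every $\hbar>0$ there is exactly one solution $\|\ \|_\hbar$ asymptotic to $h_0$. Its completion is $\CH$. The space $M_\infty=\bigcap_s\CH^s$ is preserved by multiplication by the $z_i$ and by the $Z_i^\dagger$, and (\ref{nek}) holds on it as an identity of linear operators.
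\end{theorem}

The last part gives the pre-Hilbert space asked for in \cite{AHK}. For the classical limit, define a metric $h_\hbar$ on $E$ by
\begin{equation}\label{symbol}
|e|^2_{h_\hbar}\,=\,(\pi\hbar)^{-m}e^{|x|^2/\hbar}\,\inf\{\|v\|_\hbar^2\ :\ v\in\CH,\ v(x)=e\}\ ,\qquad x\in X^\circ,\ e\in E_x\ .
\end{equation}
Call a metric {\em moderate} if near $\Sigma$ its ratio to $h^\flat$ is bounded above and below by powers of the distance to $\Sigma$.

\begin{theorem}\label{limit}
Let $h_0$ be admissible. There is a unique moderate metric $h$ on $E$ with $K(h)=0$ and $h_0^{-1}h\to1$ at infinity. As $\hbar\to0$ we have $h_\hbar\to h$, locally uniformly on $X^\circ$.
\end{theorem}

For $X=\C^n$ we have $\II=0$, and with $\CE|_Y$ trivial this is Nekrasov's second conjecture. Replacing $X$ by $\hbar^{-1/2}X$ reduces (\ref{nek}) to the case $\hbar=1$, which we assume in Sections~3 and~4.

\section{Gaussian Hermitian structures}

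In this section $h_0$ is any conical metric. Integrals are over $X^\circ$ against $e^{-r^2}\extd V$, and $\|v\|_h^2=\int|v|_h^2$. Covariant derivatives of sections use the metric $he^{-r^2}$, and $\nb$ is their $(0,1)$ part. We put $W=1+\CR(h)$.

\subsection{Metrics at the singular points}

\begin{lemma}\label{sharp}
There are a moderate metric $h^\sharp$ on $E$ and a coherent subsheaf $\CE'\subset\CE$, with quotient supported on $\Sigma$, with the following properties near $\Sigma$: $h^\sharp\ge h^\flat$, $\CR(h^\sharp)$ is bounded below, and a holomorphic section of $E$ is locally square integrable for $h^\sharp$ if and only if it extends to a section of $\CE'$.
\end{lemma}
\proof By flattening and resolution \cite{RG,Hi}, there is an ideal $\mathfrak a=(f_1,\dots,f_l)$, with zeros in $\Sigma$, whose blow-up $\pi:\tilde X\to X$ is smooth and makes the strict transform $\tilde E$ of $\CE$ locally free. Let $D$ be the divisor defined by $\mathfrak a$. The form $\omega+i\partial\db\log|f|^2$ extends to a K\"ahler form $\tilde\omega$ on $\tilde X$, with volume $\extd\tilde V$. Choose a smooth metric $\tilde h$ on $\tilde E$ and set
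\[
h^\sharp\,\extd V\,=\,\tilde h\,|f|^{-2k}\,\extd\tilde V\ .
\]
Near $\Sigma$ the curvature form of $E\otimes K_X^{-1}$ is at least $-C\tilde\omega+k(\tilde\omega-\omega)$, with $C$ independent of $k$. For large $k$ it is thus at least $-k\omega$. The locally square integrable holomorphic sections are those of $\tilde E(-kD)$. Serre's theorem, applied to the Rees module $\bigoplus_k\mathfrak a^kM$, gives $\pi_*\tilde E(-kD)=\mathfrak a^k\CE$ for large $k$, and we take this as $\CE'$.

Both $h^\flat$ and $\extd V$ extend to $\tilde X$ as sums of squares of holomorphic expressions, degenerate only on $D$. By the Nullstellensatz, their ratios to $\tilde h$ and $\extd\tilde V$ are bounded below by a power of $|f|$, and $|f|$ is bounded below by a power of the distance to $\Sigma$. These ratios are also bounded above. So $h^\sharp$ is moderate, and dominates $h^\flat$ after scaling by a constant.\quad$\square$

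\medskip
We say that a metric $h$ with $h_0^{-1}h\to1$ at infinity has {\em type $\flat$} or {\em type $\sharp$} if near $\Sigma$ it is uniformly equivalent to $h^\flat$ or $h^\sharp$ respectively. It is {\em positive} if it has type $\sharp$ and $W$ is bounded below by a positive constant. Let $\CH^s_h=\{v\in\CO:\|\rho^sv\|_h<\infty\}$ and $\CH_h=\CH_h^0$.

For type $\flat$ we have $\CH_h=\CH$. For type $\sharp$, the space $\CH_h$ contains every square integrable holomorphic section on $X^\circ$, and consists of the sections of $\CE'$ in $\CH$. It is closed, of finite codimension, and $\CH=\CH_h+M$. In either case the norms $\|\ \|_h$ and $\|\ \|_0$ on $\CH_h$ are equivalent, and their squares differ by a compact form, by Montel's theorem on $X$ or $\tilde X$.

Gluing $h^\flat$ and $h^\sharp$ to $h_0$ with one partition of unity gives conical metrics $h_1\le h_2$ of the two types. For some $C_1\ge1$ they obey
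\begin{equation}\label{Cone}
\tr\Theta(h_1)\le C_1\rho^{-2},\qquad \CR(h_2)\ge-C_1\rho^{-2}\qquad\text{on }X^\circ .
\end{equation}
We will correct them by radial weights. For a smooth, decreasing, integrable function $p(t)\ge0$ put
\begin{equation}\label{radial}
\psi=\int_{r^2}^\infty p(t)\,\extd t\ ,\qquad H_{a\bar b}=-\psi_{a\bar b}=p\,\delta_{ab}+p'\,(r^2)_a(r^2)_{\bar b}\ ,
\end{equation}
where $p,p'$ are evaluated at $r^2$. Multiplying a metric by $e^{\pm\psi}$ adds $\pm H$ to its curvature. As $|\partial r^2|\le r$, the matrix $H$ has $m-1$ eigenvalues equal to $p$ and one in $[p+r^2p',p]$.

For example, let $p$ have compact support, with $p=C_1$ on $[0,4C_1]$ and $tp'\ge-\frac14$. Then $h_2e^\psi$ is a conical positive metric, with $W\ge\frac12$.

\subsection{Weighted spaces}
We need the H\"ormander--Demailly estimate \cite{De} with its gradient term retained.

\begin{lemma}\label{L2}
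Let $h$ be any metric with $W>0$, and $\alpha$ a smooth, square integrable, $\db$-closed $E$-valued $(0,1)$-form. Suppose that $\alpha=\beta+\nb^*\gamma$, with $\gamma$ smooth and zero near $\Sigma$. Then $\db u=\alpha$ has a solution with
\[
\|u\|^2\,\le\,\|\gamma\|^2+\int\la W^{-1}\beta,\beta\ra\ ,
\]
provided that the right hand side $N$ is finite.
\end{lemma}
\proof For compactly supported $f$ the Bochner--Kodaira identity reads
\begin{equation}\label{BKid}
\|\db f\|^2+\|\db^*f\|^2\,=\,\|\nb f\|^2+\int\la Wf,f\ra\ .
\end{equation}
Regard $E$-valued $(0,q)$-forms as $(m,q)$-forms with values in the fixed Hermitian bundle $E\otimes K_X^{-1}$. The identity then holds for any K\"ahler metric, with $W$ the corresponding curvature operator. Moreover $\|u\|^2$ and $\int\la W^{-1}\beta,\beta\ra$ do not depend on the K\"ahler metric.

Near each $x\in\Sigma$ add to $\omega$ a small multiple of $-i\partial\db\big(\zeta\log(-\log|z-x|^2)\big)$, with $\zeta$ a cutoff. This gives a complete K\"ahler metric, at least $\omega/2$ and equal to $\omega$ near the support of $\gamma$. For this metric $\alpha$ is still square integrable, and Cauchy--Schwarz gives $|\la\alpha,f\ra|^2\le N(\|\db f\|^2+\|\db^*f\|^2)$. By completeness this extends to all $f$ in the domains of both $\db$ and $\db^*$. Projecting $f$ to $\ker\db$ gives $|\la\alpha,f\ra|^2\le N\|\db^*f\|^2$ on the domain of $\db^*$, and the Riesz theorem gives $u$.\quad$\square$

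\medskip
For $v\in\CH_h$ let $Q_h(v)$ be the infimum of $\sum_i\|u_i\|_h^2$ over solutions of $\db u_i=v\,\extd\bar z_i$ on $X^\circ$. Parts (a) and (b) below adapt arguments of Taylor \cite{Ta} and of Berndtsson and Charpentier \cite{BC}.

\begin{propos}\label{spaces} Let $h$ be positive and $s$ real.

a)\quad $M$ is dense in $\CH^s$.

b)\quad The pairing $\int\la v,w\ra_h$ between $\CH_h^{-s}$ and $\CH_h^{s}$ is perfect.

c)\quad Suppose that $v,t_i\in\CH_h$ obey $\la z_iw,v\ra_h=\la w,t_i\ra_h$ for all $w\in\CH_h^1$ and all $i$. Then $v\in\CH_h^1$ and $\sum\|z_iv\|_h^2=\sum\|t_i\|_h^2+Q_h(v)$.

d)\quad $M^n$ is a core for the row operator $(w_i)\mapsto\sum z_iw_i$ from $\CH^n$ to $\CH$, taken on its maximal domain.
\end{propos}
\proof For (a), by changing $h_0$ we may take $s=0$, and we may take $h$ conical with $W\ge\frac12$. For large $R$ choose $\phi_R=F(\log\rho^2)\le r^2$, with $F$ convex, increasing and eventually affine, and with $\phi_R=r^2$ for $r\le2R$. On $r\ge2R$ the form $i\partial\db\phi_R$ is at least $4R^2$ times the Fubini--Study form of $\bar X$. By Lemma~\ref{cone}, the metric $he^{r^2-\phi_R}$ therefore has $W>0$.

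Let $v\in\CH$, and let $\zeta_R$ be a standard cutoff equal to $1$ on $r\le R$ and to $0$ on $r\ge2R$. Lemma~\ref{L2} with $\gamma=0$ solves $\db u=v\,\db\zeta_R$ with
\[
\|u\|_h^2\,\le\,\int|u|_h^2\,e^{r^2-\phi_R}\,\le\,2\|v\,\db\zeta_R\|_h^2\ \longrightarrow\ 0\ .
\]
Then $\zeta_Rv-u$ lies in $\CO$ by Lemma~\ref{sharp}, and tends to $v$. It is square integrable against a power of $\rho$ times $\extd V$, so it is meromorphic along $Y$ and lies in $M$ by GAGA.

For (b), let $\lambda=(L+r^2)^s$. As $L\to\infty$, the gradient and complex Hessian of $\log\lambda$ tend uniformly to zero. Given $v\in\CH_h^{-s}$, put $f=\lambda^{-1}v$. For large $L$, Lemma~\ref{L2} for the metric $\lambda h$ solves $\db u=\db f$ with $\|u\|_{\lambda h}\le\frac12\|f\|_{\lambda h}=\frac12\|v\|_{h/\lambda}$. Then $w=f-u\in\CH_h^s$ has $\|w\|_{\lambda h}\le\frac32\|v\|_{h/\lambda}$ and $|\la v,w\ra_h|\ge\frac12\|v\|^2_{h/\lambda}$. The same holds with $s$ and $-s$ exchanged, which proves (b).

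For (c), let $u_i\perp\CH_h$ be the minimal solution of $\db u_i=v\,\extd\bar z_i$. Then $\bar z_iv-u_i-t_i$ lies in $\CH_h^{-1}$ and pairs to zero with $\CH^1_h$. By (b) we have $\bar z_iv=t_i+u_i$, and this sum is orthogonal.

For (d), first work in $\CH_h$. By (c), the adjoint of the row operator restricted to $(\CH_h^1)^n$ has domain contained in $\CH_h^1$. For $v\in\CH_h^1$ we have $\la\sum z_iw_i,v\ra_h=\sum\la w_i,\bar z_iv\ra_h$ on the whole maximal domain. So the restricted and maximal operators have the same adjoint, and $(\CH_h^1)^n$ is a core. Now use $\CH=\CH_h+M$, and (a) with $s=1$.\quad$\square$

\subsection{The self-commutator to second order}
Let $\theta:X^\circ\to[0,1]$ be smooth, zero near $\Sigma$ and equal to $1$ near infinity, with support $S$. Let $\epsilon>0$ be a smooth function such that on $S$
\begin{equation}\label{small}
\epsilon\le1,\quad|\extd\epsilon|\le\epsilon,\quad|\Theta(h)|\le\epsilon^2,\qquad |\nabla^k\theta|\le\epsilon^k,\quad|\nabla^k\II|\le\epsilon^{k+1}\quad(0\le k\le2).
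\end{equation}
Put $\chi=\theta^2$ and $\nu=\chi-\frac12\chi^2$. Thus $\nu\ge0$, and $\nu=\frac12$ where $\theta=1$.

\begin{propos}\label{second}
There is a constant $C_0$, depending only on $n$ and the rank of $E$, such that:

a)\quad If $h$ has type $\flat$ and $\tr\Theta-\nu|\II|^2\le-C_0\,\epsilon^3\,1_S$, then $Q_h(v)\ge m\|v\|_h^2$ on $\CH_h$.

b)\quad If $h$ has type $\sharp$, $W\ge\frac12$ and $\tr W^{-1}-\nu|\II|^2\le m-C_0\,\epsilon^3\,1_S$, then $Q_h(v)\le m\|v\|_h^2$ on $\CH_h$.
\end{propos}
\proof As $v$ is holomorphic,
\begin{equation}\label{comm}
\nabla_{\bar c}\nabla_bv\,=\,-(\delta_{bc}+\Theta_{b\bar c})v\ .
\end{equation}
Integration by parts gives $\int\phi^2|\nabla v|^2\le C\int(\phi^2+|\extd\phi|^2)|v|^2$ for $\phi$ compactly supported in $S$. Cutting off at infinity, we may take $\phi=\theta$ or $\phi=\theta\epsilon^{3/2}$. Hence $N=1_S|v|+\theta|\nabla v|$ is square integrable, and $\int\epsilon^3N^2\le C\int_S\epsilon^3|v|^2$. We write $\approx$ for equality up to a bounded multiple of the last integral. Quadratic expressions below are summed over $i$. Put
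\[
\alpha_i=v\,\extd\bar z_i\ ,\qquad\gamma_i=\tfrac12\chi\,\nb\alpha_i\ ,\qquad\beta_i=\alpha_i-\nb^*\gamma_i\ .
\]
By (\ref{gauss}), $|\nb\alpha|^2=|\II|^2|v|^2$ and $\la W^{\pm1}\alpha,\alpha\ra=\la(\tr W^{\pm1})v,v\ra$ pointwise.

The components of $\gamma_i$ are $T_{\bar a\bar b}v$, where $T_{\bar a\bar b}=\frac12\chi\,\overline{z_{i,ab}}$. We have $|T|\le C\theta\epsilon$, $|\nabla T|\le C\theta\epsilon^2$ and $|\nabla^2T|\le C\epsilon^31_S$. From $(\nb^*\gamma_i)_{\bar a}=-\nabla_b(T_{\bar a\bar b}v)$ and (\ref{comm}) we get
\[
\nb^*\gamma=O(\epsilon N)\ ,\qquad \nb\nb^*\gamma=\gamma+O(\epsilon^2N)\ .
\]
These tensors are square integrable and vanish near $\Sigma$, so we may integrate by parts. Writing $J(\phi)=\int\phi\,|\II|^2|v|^2$, we find
\[
\la\alpha,\nb^*\gamma\ra=J(\tfrac12\chi)\ ,\qquad\|\nb^*\gamma\|^2\approx\|\gamma\|^2=J(\tfrac14\chi^2)\ .
\]
On $S$ we have $W=1+O(\epsilon^2)$, and in case (b) the same holds for $W^{-1}$. Therefore
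\begin{align}
\int\big(\la W^{\pm1}\beta,\beta\ra-\la W^{\pm1}\alpha,\alpha\ra\big)&\approx J(\tfrac14\chi^2-\chi)\ ,\label{e1}\\
\int\big(|\nb\beta|^2-|\nb\alpha|^2\big)&\approx J(\tfrac14\chi^2-\chi)\ ,\label{e2}
\end{align}
where (\ref{e2}) uses $\nb\beta=(1-\frac12\chi)\nb\alpha+O(\epsilon^2N)$. Lemma~\ref{L2} and (\ref{e1}) give
\[
Q_h(v)\,\le\,\|\gamma\|^2+\int\la W^{-1}\beta,\beta\ra\,\approx\,\int\la(\tr W^{-1})v,v\ra-J(\nu)\ ,
\]
which proves (b).

For (a), suppose that $\db u_i=\alpha_i$ with $u_i$ square integrable. For compactly supported $f_i$, expanding $\|u-\db^*f\|^2\ge0$ and using (\ref{BKid}) gives
\[
\|u\|^2\,\ge\,2\,\mathrm{Re}\la\alpha,f\ra-\|\nb f\|^2-\int\la Wf,f\ra\ .
\]
Cutting off at infinity, we may take $f=\zeta\beta$. Here $\zeta$ vanishes within distance $d$ of $\Sigma$, equals $1$ beyond distance $2d$, and has gradient $O(d^{-1})$. For small $d$ we have $\zeta=1$ near $S$. By (\ref{gauss}), $\tr W=m+\tr\Theta-|\II|^2$ and $|\nb(\zeta\alpha)|^2=(\zeta^2|\II|^2+m|\db\zeta|^2)|v|^2$. With (\ref{e1}) and (\ref{e2}), the right hand side above is
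\[
\approx\ m\int\big(2\zeta-\zeta^2-|\db\zeta|^2\big)|v|^2-\int\zeta^2\la(\tr\Theta-\nu|\II|^2)v,v\ra\ .
\]
By hypothesis the second term absorbs the error. Near $\Sigma$ the function $|v|$ is bounded, and balls of radius $2d$ in $X$ have volume $O(d^{2m})$. As $m\ge2$, the first term tends to $m\|v\|_h^2$ when $d\to0$.\quad$\square$

\section{Hermitian structures on the dual module}

\subsection{Weak compatibility}
Let $V$ be the continuous dual of $\CO$, with $(z_i\xi)(v)=\xi(z_iv)$. By the maximum principle, $v\mapsto(z_iv)$ embeds $\CO$ as a closed subspace of $\CO^n$. So every $\xi\in V$ has the form $\sum z_i\eta_i$, by Hahn--Banach.

Hermitian forms $y(\xi,\eta)$ on $V$ are linear in $\xi$, and we write $y(\xi)=y(\xi,\xi)$. A Hilbert space continuously included in $\CO$ has a {\em dual form} $y(\xi,\eta)=\xi(k_\eta)$, where $k_\eta$ is the vector representing $\eta$. The antilinear map $\eta\mapsto k_\eta$ plays the role of $G^{-1}$ in \cite{BM}.

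\begin{defin}
A positive semidefinite form $y$ on $V$ is {\em weakly compatible} if, for all $\xi,\eta_i\in V$,
\begin{equation}\label{weak}
\sum_i\Big(y(\eta_i)-2\,\mathrm{Re}\,y(z_i\eta_i,\xi)+y(z_i\xi)\Big)+m\,y(\xi)\,\ge\,0\ .
\end{equation}
\end{defin}

The sum differs from $\sum y(\eta_i-z_i\xi)$ only in its middle term, where $z_i$ has been moved across from the conjugate side. The condition is unchanged when $z_i$ is replaced by $z_i-x_i$, as one sees by replacing $\eta_i$ by $\eta_i-\bar x_i\xi$.

We use the geometric mean of positive semidefinite forms \cite{PW,An}. There is a largest Hermitian form $q=q_1\#q_2$ with $|q(\xi,\eta)|^2\le q_1(\xi)q_2(\eta)$ for all $\xi,\eta$. If $q_1,q_2$ are represented by commuting bounded operators on a Hilbert space in which $V$ has dense image, then $q$ is represented by the square root of their product. Maximality shows that $\#$ is monotone, and continuous along pointwise decreasing sequences. Now put
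\[
A_y(\xi)=\sum_iy(z_i\xi)\ ,\qquad B_y(\xi)=\inf\Big\{\sum_iy(\eta_i)\ :\ \sum_iz_i\eta_i=\xi\Big\}\ ,
\]
\[
\mu(B,A)=\tfrac m2B+B\,\#\,\big(A+\tfrac{m^2}4B\big)\ ,\qquad\Phi(y)=\mu(B_y,A_y)\ .
\]
The map $\Phi$ is monotone, homogeneous of degree one, and continuous along decreasing sequences.

\begin{lemma}\label{wc}
If $y$ is weakly compatible then $y\le\Phi(y)$. If $y=\Phi(y)$ then $y$ is weakly compatible.
\end{lemma}
\proof Minimising over the $\eta_i$ with $\eta=\sum z_i\eta_i$ fixed, (\ref{weak}) becomes
\begin{equation}\label{block}
B_y(\eta)-2\,\mathrm{Re}\,y(\eta,\xi)+(A_y+my)(\xi)\,\ge\,0\ .
\end{equation}
Replacing $\eta$ by $\eta+\frac m2\xi$ gives the equivalent condition
\[
B_y(\eta)-2\,\mathrm{Re}\,(y-\tfrac m2B_y)(\eta,\xi)+(A_y+\tfrac{m^2}4B_y)(\xi)\,\ge\,0\ .
\]
This says that $y-\frac m2B_y$ obeys the inequality which defines the geometric mean in $\Phi(y)$.\quad$\square$

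\medskip
Now take any Hilbert norm on $\CH$ equivalent to $\|\ \|_0$, with dual form $y$. Let $\sA$ be the self-adjoint operator of the closed form $\sum\|Z_i^\dagger v\|^2$. Let $\sB$ be that of $\sum\|z_iv\|^2$ on $\CH^1$. The operator $\sB$ has a bounded inverse, and $M$ is a form core for it by Proposition~\ref{spaces}(a). So the norm is a solution exactly when $\sB=\sA+m$.

\begin{propos}\label{fixed}
If $\sB\ge\sA+m$ in the sense of forms, then $\Phi(y)\le y$. Moreover $\sB=\sA+m$ if and only if $\Phi(y)=y$.
\end{propos}
\proof We have $Z_i^\dagger k_\xi=k_{z_i\xi}$, so $A_y(\xi)=\|\sA^{1/2}k_\xi\|^2$. The adjoint of the densely defined operator $k_\xi\mapsto(k_{z_i\xi})$ is the maximal row operator. By Proposition~\ref{spaces}(d), the $k_\xi$ are therefore a core for $\sA^{1/2}$.

Next, a vector of $\CH^n$ is annihilated by all $(\eta_i)\in V^n$ with $\sum z_i\eta_i=0$ exactly when it is $(z_iv)$ for some $v\in\CO$, and then $v\in\CH^1$. Hence $B_y$ is the dual form of $\sum\|z_iv\|^2$ on $\CH^1$, that is, $B_y(\xi)=\|\sB^{-1/2}k_\xi\|^2$.

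Let $B'(\xi)=\|(\sA+m)^{-1/2}k_\xi\|^2$. On the domain of $\sA^{1/2}$ with its graph norm, $B'$ and $A_y$ are represented by bounded functions of $\sA$. For $t\ge0$ and $s=(t+m)^{-1}$ we have $s(t+\frac{m^2}4s)=(1-\frac m2s)^2$. It follows that
\[
\mu(B',A_y)\,=\,y\ .
\]
If $\sB\ge\sA+m$ then $B_y\le B'$, so $\Phi(y)\le y$, with equality if $\sB=\sA+m$.

Conversely suppose that $\Phi(y)=y$. By (\ref{block}), $|\eta(k_\xi)|^2\le B_y(\eta)(A_y+my)(\xi)$ for all $\eta$. So $k_\xi\in\CH^1$ and $\sum\|z_ik_\xi\|^2\le(A_y+my)(\xi)$. As the $k_\xi$ are a core, $\sB\le\sA+m$, and so $B_y\ge B'$. Then
\[
y\,=\,\mu(B_y,A_y)\,\ge\,\tfrac m2(B_y-B')+\mu(B',A_y)\,=\,\tfrac m2(B_y-B')+y\ ,
\]
which forces $B_y=B'$.\quad$\square$

\subsection{Uniqueness, and existence between barriers}

\begin{propos}\label{unique}
At most one solution is asymptotic to $h_0$.
\end{propos}
\proof Let $\|\ \|_1,\|\ \|_2$ be two, with dual forms $y_1,y_2$, and let $\lambda$ be least with $\|v\|_2^2\le\lambda\|v\|_1^2$ on $\CH$. By symmetry it is enough to exclude $\lambda>1$. In that case, as the two forms differ by a compact one, equality holds precisely on a subspace $U\ne0$ of finite dimension.

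Dually $y_1\le\lambda y_2$ on $\CH^*$, with equality on a subspace of the same dimension. As both forms are fixed by $\Phi$, monotonicity of $\#$ gives
\[
\lambda y_2-y_1\,\ge\,\tfrac m2(\lambda B_{y_2}-B_{y_1})\,\ge\,0
\]
on $V$, and by density on $\CH^*\subset(\CH^1)^*$. So $B_{y_1}=\lambda B_{y_2}$ on a subspace of dimension $\dim U$. Dualising again, $\sum\|z_iv\|_2^2=\lambda\sum\|z_iv\|_1^2$ on a subspace $U'\subset\CH^1$ with $\dim U'=\dim U$. This means that $z_iU'\subset U$ for every $i$.

As $m\ge2$, there are linear forms $\ell_1,\ell_2$ of which no nontrivial combination vanishes on a component of $X$. Every such combination acts injectively on $\CO$. So $\ell_1,\ell_2:U'\to U$ are bijections. An eigenvector of $\ell_1^{-1}\ell_2$ is killed by some $\ell_2-t\ell_1$, a contradiction.\quad$\square$

\begin{defin}
A {\em pair of barriers} consists of metrics $h_-\le h_+$, with $h_-$ of type $\flat$ and $h_+$ positive, such that $Q_{h_-}(v)\ge m\|v\|^2_{h_-}$ on $\CH_{h_-}$ and $Q_{h_+}(v)\le m\|v\|^2_{h_+}$ on $\CH_{h_+}$.
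\end{defin}

\begin{propos}\label{perron}
Given a pair of barriers, there is a solution asymptotic to $h_0$ with $\|v\|_{h_-}\le\|v\|\le\|v\|_{h_+}$ for all $v\in\CH$. (The last term may be infinite.)
\end{propos}
\proof Let $y_\pm$ be the dual forms of $\CH_{h_\pm}$, so that $y_+\le y_-$. In $\CH_{h_+}$ apply Proposition~\ref{spaces}(c) to $v=k_\xi$ and $t_i=k_{z_i\xi}$. It gives $\sum\|z_ik_\xi\|^2\le(A_{y_+}+my_+)(\xi)$. As $y_+(z_i\eta_i,\xi)=\eta_i(z_ik_\xi)$, Cauchy--Schwarz shows that $y_+$ is weakly compatible.

Let $\Pi$ be the orthogonal projection from the $L^2$ space of $h_-$ to $\CH$. For this norm and $v\in\CH^1$ we have $Z_i^\dagger v=\Pi\bar z_iv$, and
\[
\sum\|z_iv\|^2-\sum\|Z_i^\dagger v\|^2\,=\,\sum\|(1-\Pi)\bar z_iv\|^2\,\ge\,Q_{h_-}(v)\,\ge\,m\|v\|^2 .
\]
Thus $\Phi(y_-)\le y_-$ by Proposition~\ref{fixed}. The iterates $\Phi^k(y_-)$ decrease to a fixed point $y$, which is weakly compatible by Lemma~\ref{wc}. Any weakly compatible $y'\le y_-$ obeys $y'\le\Phi^k(y')\le\Phi^k(y_-)$. So $y$ is the largest weakly compatible form below $y_-$, and in particular $y\ge y_+$.

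We must show that $y$ has not degenerated at $\Sigma$. Relative to $y_-$ it is given by an operator $0\le T\le1$ on $\CH$. The range $\CH'$ of $T^{1/2}$ consists of those $v\in\CH$ for which $|\xi(v)|^2/y(\xi)$ is bounded, and it contains $\CH_{h_+}$.

The construction applies equally to the map $\Phi_x$ defined with coordinates $z_i-x_i$, for any $x\in\C^n$. It produces the same $y$, because weak compatibility does not depend on $x$. So $y=\Phi_x(y)$, and hence
\[
y(\xi)\,\ge\,\tfrac m2\inf\Big\{\sum y(\eta_i)\ :\ \sum(z_i-x_i)\eta_i=\xi\Big\}\ .
\]
Therefore, if $v\in M$ and $(z_i-x_i)v\in\CH'$ for all $i$, then $v\in\CH'$. A finite product of maximal ideals multiplies $M$ into $\CH_{h_+}$. Removing these ideals one at a time gives $M\subset\CH'$, and so $\CH'=\CH_{h_+}+M=\CH$.

Thus $T$ is invertible, and $y$ is the dual form of an equivalent norm on $\CH$. This is a solution by Proposition~\ref{fixed}, and it obeys the stated bounds. Finally, the bounded form $\|\ \|^2-\|\ \|_0^2$ lies between two compact forms on the subspace $\CH_{h_+}$ of finite codimension, so it is compact.\quad$\square$

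\subsection{Construction of barriers}

\begin{propos}\label{barriers}
If $h_0$ is admissible then there is a pair of barriers $h_\pm$. They can be chosen so that $\pm K(h_\pm)\ge c\rho^{-3}$ on $X^\circ$ for some $c>0$, while $\tr\Theta(h_-)\le-c$ and $\CR(h_+)\ge1$ near $\Sigma$.
\end{propos}
\proof With $C_1$ as in (\ref{Cone}), put $b=256\,mC_1$ and $\delta=1/(32b)$. For large $L$ let
\[
p(t)=b\,(1+t/L^2)^{-1-\delta},\qquad R=L^{1+1/\delta},\qquad h_-=h_1e^{-\psi},\qquad h_+=h_2e^{\psi},
\]
with $\psi$ and $H$ as in (\ref{radial}). As $\psi$ is positive and tends to zero at infinity, $h_-\le h_+$ have types $\flat$ and $\sharp$. The exceptional eigenvalue of $H$ is at least $-\delta p$ everywhere, and at least $p/2$ for $r\le L/2$. In particular $\tr H\ge p/2$. Using $R^{2\delta}=L^{2+2\delta}$, we also have
\begin{equation}\label{pbounds}
p\ge\tfrac b8\rho^{-2}=32\,mC_1\rho^{-2}\quad(r\le2R),\qquad \tfrac b4R\,r^{-3}\le p\le b\,r^{-2}\quad(r\ge R).
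\end{equation}
Take $\theta$ to be a fixed function of $r/R$, zero for $r\le R$ and $1$ for $r\ge2R$. For large $L$, (\ref{small}) holds for both metrics with $\epsilon=\Lambda/\rho$, where $\Lambda$ is independent of $L$. By (\ref{pbounds}), any fixed multiple of $r^{-3}$ is an arbitrarily small multiple of $p$ on $r\ge R$ once $L$ is large. This applies to $C_0\epsilon^3$ and to $K(h_0)$.

For $r\le2R$ we have $\tr\Theta(h_-)\le C_1\rho^{-2}-p/2\le-p/4$. For $r\ge2R$ we have $\nu=\frac12$ and $K(h_-)=K(h_0)-\tr H\le-p/4$. So Proposition~\ref{second}(a) applies to $h_-$.

For $h_+$ there are three regions. If $r\le L/2$ then $\CR(h_+)\ge b/4-C_1\ge1$, so $\tr W^{-1}\le m$.

If $L/2\le r\le2R$, put $e=\delta p+C_1\rho^{-2}$. Then $e\le\frac1{16}\min(p,1)$ for large $L$. From $W\ge1+H-C_1\rho^{-2}$ we get $W\ge\frac12$ and
\[
\tr W^{-1}\,\le\,\frac{m-1}{1+p/2}+\frac1{1-e}\,\le\,m-\tfrac13\min(p,1)+2e\,\le\,m-\tfrac15\min(p,1)\ .
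\]

If $r\ge2R$ then $\CR(h_+)=O(r^{-2})$ uniformly in $L$, and
\[
\tr W^{-1}-\tfrac12|\II|^2\,=\,m-K(h_0)-\tr H+O(r^{-4})\,\le\,m-p/4\ .
\]
So Proposition~\ref{second}(b) applies to $h_+$.

Finally, for $r\le2R$ we have $K(h_+)\ge\tr\CR(h_+)\ge p/2-mC_1\rho^{-2}\ge p/4$, and for $r\ge2R$ we have $K(h_+)=K(h_0)+\tr H\ge p/4$. Thus $\pm K(h_\pm)\ge p/4$ everywhere, and the remaining assertions follow.\quad$\square$

\subsection{Smooth vectors}

\begin{propos}\label{smooth}
For a solution asymptotic to $h_0$, the $Z_i^\dagger$ preserve $M_\infty$.
\end{propos}
\proof Take a conical positive metric $h$, and write $\CH^s=\CH_h^s\oplus F$ with $F\subset M$ of finite dimension. As a reference, use $\la\ ,\ \ra_h$ extended so that this sum is orthogonal. We denote its adjoints by $*$.

By Proposition~\ref{spaces}(b), $\CH^s$ and $\CH^{-s}$ are dual, and the Bergman projection of $h$ is bounded for every weight $\rho^{2s}$. So the $\CH^s$ form an interpolation scale, and $Z_i,Z_i^*:\CH^s\to\CH^{s-1}$ are bounded. By Proposition~\ref{spaces}(c), the common domain of the $Z_i^*$ in $\CH$ is $\CH^1$. We will use the fact that an operator bounded at two levels of such a scale, and compact at one of them, is compact strictly between them \cite{Cw}.

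The operator $\sum Z_i^*Z_i:\CH^{s+1}\to\CH^{s-1}$ is Fredholm of index zero. Indeed, on $\CH_h^{s+1}$ it is given, up to a compact term, by the perfect pairing for the metric $(L+r^2)h$, which is positive for large $L$. The operator $\sum[Z_i^*,Z_i]:\CH^1\to\CH^{-1}$ is compact, as up to finite rank it is given by the form $Q_h\le C\|\ \|_h^2$. By interpolation it is compact at every level. Hence $\sum Z_iZ_i^*:\CH^{s+1}\to\CH^{s-1}$ is also Fredholm of index zero.

Write the solution as $\la gv,w\ra$ relative to the reference, with $g-1$ compact. Then $Z_i^\dagger=g^{-1}Z_i^*g$. The equation $\sB=\sA+m$ says that $g\CH^1=\CH^1$ and that, as maps $\CH^1\to\CH^{-1}$,
\[
\mathsf b=g\,\mathsf a\,g\ ,\qquad\text{where}\quad\mathsf b=\sum Z_i^*gZ_i\ ,\quad\mathsf a=\sum Z_ig^{-1}Z_i^*+mg^{-1}.
\]
Suppose that $g^{\pm1}$ are bounded on $\CH^s$ for $|s|\le s_0$. By duality and interpolation this holds for $s_0=1$. For $s=s_0-\frac12$, the operators $g^{\pm1}-1$ are compact on $\CH^s$. So $\mathsf a,\mathsf b:\CH^{s+1}\to\CH^{s-1}$ are Fredholm of index zero. They are injective on $\CH^1$ by positivity, and so are isomorphisms. Then $g=\mathsf a^{-1}g^{-1}\mathsf b$ is an automorphism of $\CH^{s+1}$, and we may increase $s_0$ by $\frac12$. By induction $g^{\pm1}$ preserve every $\CH^s$.\quad$\square$

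\medskip
Theorem~\ref{main} now follows from Propositions~\ref{unique}, \ref{perron}, \ref{barriers} and~\ref{smooth}.

\section{The classical limit}

In this section $h_0$ is admissible, and $h_\pm$ are the metrics given by Proposition~\ref{barriers} for $\hbar=1$. We use the function $\Gamma=\sum_{x\in\Sigma}|z-x|^{-1}$. It has $\Delta\Gamma\le0$ on $X^\circ$, because $\Delta r^{-1}\le(\frac34-\frac m2)r^{-3}$ for any choice of origin.

\subsection{The classical solution}
We recall two results on the equation $K(h)=0$. Its scalar term can be removed on a compact domain by a conformal change. On a compact K\"ahler manifold with smooth boundary, and no closed component, the Dirichlet problem is always soluble \cite{Do}. A solution bounded above and below on a ball has all derivatives bounded on a smaller ball, in terms of these bounds and the background geometry \cite{BS}, \cite[Appendix C]{JW}.

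\begin{propos}\label{classical}
There is a unique moderate $h$ with $K(h)=0$ and $h_0^{-1}h\to1$ at infinity. It obeys $h_-\le h\le h_+$, and $\nabla^k(h_0^{-1}h)=O(r^{-k})$ at infinity.
\end{propos}
\proof If $K(h')\le0\le K(h'')$, then the logarithm $\ell$ of the largest eigenvalue of $h'$ relative to $h''$ is subharmonic. To see this at a point, extend a top eigenvector to a holomorphic section $v$ whose $h''$-covariant derivative vanishes there. Then $\log|v|^2_{h'}-\log|v|^2_{h''}$ touches $\ell$ from below, and has nonnegative Laplacian at the point.

Solve the Dirichlet problem with boundary value $h_-$ on an exhaustion of $X^\circ$. By the maximum principle the solutions lie between $h_-$ and $h_+$, so a subsequence converges to a solution $h$ with the same bounds. The interior estimate on rescaled annuli gives the derivative bounds.

For two moderate solutions and any $s>0$, the function $\ell-s\Gamma$ is subharmonic. It tends to $-\infty$ at $\Sigma$ and to $0$ at infinity, so it is at most $0$. Let $s\to0$ and exchange the two solutions.\quad$\square$

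\subsection{Convergence}
We cannot apply Proposition~\ref{second} to $h$ itself, as we have no control of its curvature at $\Sigma$. Instead we approximate it from both sides.

\begin{lemma}\label{glue}
There are metrics $k_-\le h\le k_+$, arbitrarily close to $h$ on any given compact subset of $X^\circ$, which after rescaling form a pair of barriers for all sufficiently small $\hbar$.
\end{lemma}
\proof Let $0<s<1$. Let $\zeta$ be a standard cutoff, zero within distance $d$ of $\Sigma$ and equal to $1$ beyond distance $2d$. Put
\[
\phi=(1-s)\zeta^2e^{-s\Gamma},\qquad k_-=\phi\,h+s\,h_-\ ,\qquad k_+^{-1}=\phi\,h^{-1}+s\,h_+^{-1}.
\]
Then $k_-\le h\le k_+$, these metrics have types $\flat$ and $\sharp$, and their curvatures are $O(r^{-2})$ at infinity. They tend to $h$ on compact sets as $s,d\to0$.

Curvature decreases in holomorphic subbundles. Applying this to the diagonal in $E\oplus E$ gives, as Hermitian forms,
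\[
k_-K(k_-)\,\le\,-(\phi\,\Delta\log\phi)\,h+s\,h_-K(h_-)\ ,
\]
where the first coefficient is extended continuously by zero to $\{\zeta=0\}$. As $\Delta\Gamma\le0$, this coefficient is nonpositive except in the shell where $\zeta$ varies. There it is at most $Cd^{-2}e^{-s/(2d)}$, while $h_-^{-1}h$ is bounded by a power of $d^{-1}$. For fixed $s$ and small $d$ we therefore have $k_-K(k_-)\le-\frac12sc\rho^{-3}h_-$.

The same argument applies to $k_+^{-1}$ on the dual bundle. So for some $c'>0$ we have $\pm K(k_\pm)\ge c'\rho^{-3}$ beyond distance $d/4$ from $\Sigma$. Within distance $d$, the $k_\pm$ are constant multiples of $h_\pm$.

Choose $\theta$ to be zero within distance $d/3$ of $\Sigma$ and $1$ beyond distance $d/2$. Passing to $\hbar^{-1/2}X$ multiplies $\Theta$, $\CR$ and $|\II|^2$ by $\hbar$. For small $\hbar$ it gives (\ref{small}) with $\epsilon=\Lambda\hbar^{1/2}/\rho$, where $\rho$ is the original function and $\Lambda$ is independent of $\hbar$. The error term in Proposition~\ref{second} is thus $O(\hbar^{3/2}\rho^{-3})$.

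Where $\theta=1$, the left hand sides of the two conditions in that proposition are
\[
\hbar K(k_-)\qquad\text{and}\qquad m-\hbar K(k_+)+O(\hbar^2\rho^{-4})\ .
\]
Where $\theta<1$ they are at most $-c\hbar$ and $m/(1+\hbar)$, by Proposition~\ref{barriers}. So both conditions hold for small $\hbar$, as does $W=1+\hbar\CR(k_+)\ge\frac12$.\quad$\square$

\medskip
\noindent{\bfseries Proof of Theorem~\ref{limit}:}\quad By Propositions~\ref{perron} and~\ref{unique}, for small $\hbar$ we have
\[
\int_{X^\circ}|v|^2_{k_-}e^{-r^2/\hbar}\,\extd V\ \le\ \|v\|_\hbar^2\ \le\ \int_{X^\circ}|v|^2_{k_+}e^{-r^2/\hbar}\,\extd V\ .
\]
It remains to use the usual peak section argument \cite{Ti}. For $x\in X^\circ$ write $v=\tilde v\,e^{\la z-x,x\ra/\hbar}$, so that
\[
e^{|x|^2/\hbar}\,|v|^2e^{-r^2/\hbar}\,=\,|\tilde v|^2e^{-|z-x|^2/\hbar}\ .
\]
Orthogonal projection to the tangent space gives coordinates $w$ with $|z-x|^2=|w|^2+O(|w|^4)$. The mean value inequality on $|w|\le\hbar^{1/3}$ then shows that $h_\hbar(x)\ge(1-o(1))k_-(x)$.

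In the other direction, let $\tilde v$ be a local holomorphic section through $e$, multiplied by a fixed cutoff. Its weighted square norm is $(\pi\hbar)^m(|e|^2_{k_+}+o(1))$, and that of $\db\tilde v$ is exponentially small. Lemma~\ref{L2} for $k_+$ makes it holomorphic by an exponentially small correction. The value of the correction at $x$ is also exponentially small, by the mean value inequality. Doing this for a basis of $E_x$ gives $h_\hbar(x)\le(1+o(1))k_+(x)$.

Both estimates are locally uniform in $x$. Now let $k_\pm\to h$.\quad$\square$

\section{Example: Cones over projective manifolds}

\subsection{Graded solutions}
On a cone the solution can be described entirely by finite matrices.

\begin{corol}
Let $Y\subset\mathbb P^{n-1}$ be a connected projective manifold of dimension $m-1\ge1$, and $F$ a polystable bundle on it. Then there are inner products on the spaces $M_k=H^0(Y,F(k))$, for $k\ge0$, such that the multiplication maps $Z_i:M_k\to M_{k+1}$ obey (\ref{nek}) on $\bigoplus_kM_k$.
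\end{corol}
\proof The module $M=\bigoplus_kM_k$ is torsion free on the cone over $Y$. Away from the vertex its sheaf is the pull back of $F$, which extends to the projective cone. Take an admissible metric of the form $r^{2\kappa}h_Y$. The circle action defining the grading preserves $\|\ \|_0$ and sends solutions to solutions. By uniqueness it preserves the solution of Theorem~\ref{main}, so the $M_k$ are orthogonal.\quad$\square$

\subsection{The quadric cone}
Let $M=\C[z]/(\sum z_i^2)$ with $n\ge3$, so that $m=n-1$. Here $|\II|^2=(m-1)r^{-2}$, and $K(r^{2\kappa})=0$ requires $\kappa=-\frac12$. We can check this value independently.

The solution is $SO(n)$ invariant and each $M_k$ is irreducible, so $\sum Z_i^\dagger Z_i$ acts on $M_k$ by a scalar $b_k$. Taking the trace of (\ref{nek}) over degrees at most $k$ gives
\[
b_k\,=\,m\hbar\,\frac{\dim M_{\le k}}{\dim M_k}\,=\,\hbar\,\frac{(2k+n-1)(k+n-2)}{2k+n-2}\,=\,\hbar\,\big(k+m-\tfrac12+O(k^{-1})\big)\ .
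\]
For the measure $r^{2\kappa}e^{-r^2/\hbar}\extd V$ on the cone, the corresponding scalar is $\hbar(k+m+\kappa)$. This confirms $\kappa=-\frac12$. It also shows that the solution is not even equivalent to the plain Gaussian norm, which has $\kappa=0$. So the twist by $K_X^{-1/2}$ cannot be omitted.

\subsection{A remark on the boundary condition}
For $X=\C^n$ it is tentatively suggested in \cite{BK} that $[Z_i^\dagger,Z_j]-\hbar\delta_{ij}$ should be trace class. This would exclude the simplest known instanton \cite{Ne,KS}, for which $M$ is the ideal of the origin.

Indeed, for $\hbar=1$ the same trace calculation shows that $Z_i$ acts in degree $k$ as $w_k^{1/2}$ times the standard creation operator, where $w_k=1-\binom{k+n}{n}^{-1}$. Then $[Z_1^\dagger,Z_2]$ acts as $(w_k-w_{k-1})\,z_2\,\partial/\partial z_1$. Its trace norm in degree $k$ has order $k^{-n-1}k^n=k^{-1}$, which is not summable. This is why we have imposed the boundary condition on the Hermitian structure instead.

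\begin{thebibliography}{99}
\bibitem{An} T. Ando, Concavity of certain maps on positive definite matrices and applications to Hadamard products, Linear Algebra Appl. 26 (1979).
\bibitem{AHK} J. Arnlind, J. Hoppe \& M. Kontsevich, Quantum minimal surfaces, arXiv:1903.10792.
\bibitem{Ba} S. Bando, Einstein--Hermitian metrics on non-compact K\"ahler manifolds, in {\em Einstein Metrics and Yang--Mills Connections}, Dekker, 1993.
\bibitem{BS} S. Bando \& Y.-T. Siu, Stable sheaves and Einstein--Hermitian metrics, in {\em Geometry and Analysis on Complex Manifolds}, World Scientific, 1994.
\bibitem{BM} E.J. Beggs \& S. Majid, $*$-Compatible connections in noncommutative Riemannian geometry, J. Geom. Phys. 61 (2011).
\bibitem{Be} B. Berndtsson, Curvature of vector bundles associated to holomorphic fibrations, Ann. of Math. 169 (2009).
\bibitem{BC} B. Berndtsson \& Ph. Charpentier, A Sobolev mapping property of the Bergman kernel, Math. Z. 235 (2000).
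\bibitem{BK} G. Bhattacharya \& M. Kontsevich, A generalization of King's equation via noncommutative geometry, arXiv:2003.03171.
\bibitem{CDHM} P.A. Clarkson, A. Dzhamay, A.N.W. Hone \& B. Mitchell, Special solutions of a discrete Painlev\'e equation for quantum minimal surfaces, arXiv:2503.14436.
\bibitem{CT} L. Cornalba \& W. Taylor, Holomorphic curves from matrices, Nucl. Phys. B 536 (1998).
\bibitem{Cw} M. Cwikel, Real and complex interpolation and extrapolation of compact operators, Duke Math. J. 65 (1992).
\bibitem{De} J.-P. Demailly, Estimations $L^2$ pour l'op\'erateur $\db$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete, Ann. Sci. \'Ecole Norm. Sup. 15 (1982).
\bibitem{Do} S.K. Donaldson, Boundary value problems for Yang--Mills fields, J. Geom. Phys. 8 (1992).
\bibitem{FH} G. Felder \& J. Hoppe, Orthogonal polynomials with complex densities and quantum minimal surfaces, arXiv:2504.06197.
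\bibitem{Fu} K. Furuuchi, Instantons on noncommutative $\mathbb R^4$ and projection operators, Prog. Theor. Phys. 103 (2000).
\bibitem{GR} H. Grauert \& R. Remmert, {\em Theory of Stein Spaces}, Springer, 1979.
\bibitem{Hi} H. Hironaka, Resolution of singularities of an algebraic variety over a field of characteristic zero, Ann. of Math. 79 (1964).
\bibitem{JW} A. Jacob \& T. Walpuski, Hermitian Yang--Mills metrics on reflexive sheaves over asymptotically cylindrical K\"ahler manifolds, Comm. Partial Differential Equations 43 (2018).
\bibitem{KS} P. Kraus \& M. Shigemori, Non-commutative instantons and the Seiberg--Witten map, JHEP 06 (2002) 034.
\bibitem{Ne} N. Nekrasov, Noncommutative instantons revisited, arXiv:hep-th/0010017.
\bibitem{NS} N. Nekrasov \& A. Schwarz, Instantons on noncommutative $\mathbb R^4$, and $(2,0)$ superconformal six dimensional theory, Comm. Math. Phys. 198 (1998).
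\bibitem{PW} W. Pusz \& S.L. Woronowicz, Functional calculus for sesquilinear forms and the purification map, Rep. Math. Phys. 8 (1975).
\bibitem{RG} M. Raynaud \& L. Gruson, Crit\`eres de platitude et de projectivit\'e, Invent. Math. 13 (1971).
\bibitem{Ta} B.A. Taylor, On weighted polynomial approximation of entire functions, Pacific J. Math. 36 (1971).
\bibitem{Ti} G. Tian, On a set of polarized K\"ahler metrics on algebraic manifolds, J. Differential Geom. 32 (1990).
\bibitem{UY} K. Uhlenbeck \& S.-T. Yau, On the existence of Hermitian--Yang--Mills connections in stable vector bundles, Comm. Pure Appl. Math. 39 (1986).
\end{thebibliography}

\end{document}
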